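\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\qed{\quad \vrule height7.5pt width4.17pt depth0pt}
\newcommand{\R}{\mathbf{R}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}[1]{\noindent\textbf{Proof of Lemma \ref{#1}.}\ }
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Universal Self-Similar Blow-up for the Heat Equation with a Noise Term}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $u\ge0$ solve
\[
u_t=u_{xx}+u^\gamma\dot W
\]
on an interval, with Dirichlet boundary conditions and space-time white
noise $\dot W$. Mueller proved that for $\gamma>3/2$ the blow-up time
$\sigma$ is finite with positive probability.

We describe the singularity for every $\gamma>3/2$. Blow-up takes place at
a single point $\xi$. With $\kappa=1/(2(\gamma-1))$, the rescaled solution
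$r^\kappa u(\sigma+r^2t,\xi+rx)$ converges as $r\to0$, locally in total
variation, to a scale invariant random field whose law depends only on
$\gamma$. Almost surely,
\[
u(t,x)=\left(\sqrt{\sigma-t}+|x-\xi|\right)^{-\kappa+o(1)}
\]
near the singularity, and the $o(1)$ cannot be removed. On a bounded
interval, the same limit appears after adding a reaction term
$\pm u^\beta$ with $\gamma\le\beta<4\gamma-3$.
\end{abstract}

\section{Introduction}

Let $\I\subset\R$ be an open interval, possibly unbounded. Our subject is
the equation
\begin{eqnarray}
\label{spde}
u_t&=&u_{xx}+u^\gamma\dot W,\qquad t>0,\ x\in\I\\
u(t,x)&=&0,\qquad x\in\partial\I\nonumber\\
u(0,x)&=&u_0(x)\nonumber
\end{eqnarray}
driven by space-time white noise. Throughout, $u_0$ is continuous,
nonnegative, integrable and not identically zero, and it tends to 0 at both
ends of $\I$. The solution exists up to the time $\sigma$ at which it
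becomes unbounded. Blow-up means that $\sigma<\infty$.

For the deterministic equation $w_t=w_{xx}+w^\beta$, the theory went on from
the existence of blow-up \cite{fuj66} to its description. Friedman and
McLeod \cite{fm85} gave conditions for blow-up at a single point, and for
the rate $(T-t)^{-1/(\beta-1)}$. Giga and Kohn \cite{gk85} found the limit
of the rescaled solution, and Filippas and Kohn \cite{fk92} refined their
asymptotics. Behind these results is the fact that a high peak follows the
equation $w'=w^\beta$.

For (\ref{spde}), the known results concern the existence of blow-up. It
does not occur for $\gamma<3/2$ \cite{mue91l}. Mueller and Sowers
\cite{ms93} showed that it does occur for large $\gamma$, and Mueller
\cite{mue00} extended this to all $\gamma>3/2$. Salins \cite{sal25}, working
on the circle, ruled it out at $\gamma=3/2$. Equations with an additional
reaction term are treated in \cite{jo25} and \cite{sz26}. We know of no
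result, for any $\gamma$, on the number of blow-up points, the rate of
blow-up, or the shape of the singularity. There is no ordinary differential
equation to serve as a guide, since $dX=X^\gamma dB$ never explodes. Nor is
there a deterministic profile to perturb, as there is for the stochastic
wave maps of \cite{ghl25}.

We answer these three questions. From now on $\gamma>3/2$ and
\[
\kappa=\frac1{2(\gamma-1)}\in(0,1).
\]
Extend $u$ by 0 for $x\notin\I$, and by $u_0$ for $t<0$. Let $\mathbf H$ be
the half plane $(-\infty,0]\times\R$ with the origin removed. For
$z=(t,x)$, put $|z|=\max(|t|^{1/2},|x|)$, and let
$B_R=\{z\in\mathbf H:|z|\le R\}$. We give $C(\mathbf H)$ the topology of
locally uniform convergence, and define
$\mathcal S_aU(t,x)=a^\kappa U(a^2t,ax)$ for $a>0$.

\begin{theorem}
\label{t1}
Let $u$ solve (\ref{spde}) with $\gamma>3/2$.

(i) Almost surely on $\{\sigma<\infty\}$, there is a point $\xi\in\I$ such
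that $u$ is bounded outside each neighborhood of $(\sigma,\xi)$ and extends
continuously to $([0,\sigma]\times\R)\setminus\{(\sigma,\xi)\}$.

(ii) Define
\[
U_r(t,x)=r^\kappa u(\sigma+r^2t,\xi+rx),\qquad (t,x)\in\mathbf H.
\]
There is a probability measure $\Pi$ on $C(\mathbf H)$, depending only on
$\gamma$, with the following property. Let $A\subset\{\sigma<\infty\}$ be
any event of positive probability determined by $u$, and let $R<\infty$.
As $r\to0$, the conditional law of $U_r|_{B_R}$ given $A$ converges in total
variation to the law of $U|_{B_R}$, where $U$ has law $\Pi$.

(iii) The measure $\Pi$ is invariant and mixing under the group
$(\mathcal S_a)$.
\end{theorem}

Thus the singularity retains no memory of the initial function, the
interval, or the time and place at which it forms. The next theorem gives
its size.

\begin{theorem}
\label{t2}
Let $u$ solve (\ref{spde}) with $\gamma>3/2$, and condition on
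$\sigma<\infty$.

(i) Almost surely, as $(t,x)\to(\sigma,\xi)$ with $t\le\sigma$,
\[
u(t,x)=\left(\sqrt{\sigma-t}+|x-\xi|\right)^{-\kappa+o(1)}.
\]
In particular, $\|u(t)\|_\infty=(\sigma-t)^{-\kappa/2+o(1)}$ and
$u(\sigma,x)=|x-\xi|^{-\kappa+o(1)}$.

(ii) As $r\to0$, $r^\kappa\|u(\sigma-r^2)\|_\infty$ converges in law to
$\sup_xU(-1,x)$, which is almost surely positive and finite.

(iii) Almost surely,
\[
\liminf_{t\uparrow\sigma}\,(\sigma-t)^{\kappa/2}\|u(t)\|_\infty=0,\qquad
\limsup_{t\uparrow\sigma}\,(\sigma-t)^{\kappa/2}\|u(t)\|_\infty=\infty.
\]
\end{theorem}

So the blow-up is self-similar in law, but along a single path there is no
limiting profile. Note that $|x|^{-\kappa}$ is locally integrable exactly
when $\gamma>3/2$.

\begin{theorem}
\label{t3}
Let $\I$ be bounded and $3/2<\gamma\le\beta<4\gamma-3$. Let $b$ be locally
Lipschitz on $[0,\infty)$, with $|b(u)|\le C_b(u^\gamma+u^\beta)$. Then
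Theorems \ref{t1} and \ref{t2} hold for the equation
$u_t=u_{xx}+b(u)+u^\gamma\dot W$, with the same $\kappa$ and the same $\Pi$.
\end{theorem}

For $b(u)=u^\beta$, the noise therefore replaces the classical exponent
$1/(\beta-1)$ by the smaller exponent $1/(4(\gamma-1))$.

Next we fix notation and list the known facts that we use. Let $G(t,x)$ be
the heat kernel of $\R$, let $G(t,x,y)$ be the Dirichlet heat kernel of
$\I$, and let $G_t$ be the Dirichlet semigroup. With $C$ independent of
$\I$,
\begin{equation}
\label{kernel}
0\le G(t,x,y)\le G(t,x-y),\qquad
|\partial_xG(t,x,y)|\le Ct^{-1/2}G(2t,x-y).
\end{equation}
The second bound comes from the method of images for $t\le|\I|^2$, and from
the eigenfunction expansion otherwise. Write
\begin{eqnarray*}
G*f(t,x)&=&\int_0^t\!\int_\I G(t-s,x,y)f(s,y)\,dyds,\\
G\diamond f(t,x)&=&\int_0^t\!\int_\I G(t-s,x,y)f(s,y)\,W(dyds),
\end{eqnarray*}
the latter in the sense of Walsh \cite{wal86}. To define $G*\partial_xf$, we
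move the derivative onto the kernel. Equation (\ref{spde}) means
$u=G_tu_0+G\diamond g(u)$, where $g(u)=(u^+)^\gamma$. Put
$g_N(u)=g(u\wedge N)$, and
\[
\nu=3/\kappa=6(\gamma-1),\qquad q=6\gamma,\qquad
\|f\|=\|f\|_q+\|f\|_\infty.
\]
Then $2\gamma<\nu<q$, and the first inequality is equivalent to
$\gamma>3/2$. Let $\mathcal D(\I)$ be the set of nonnegative
$y\in C_0(\R)\cap L^q$ which vanish off $\I$. We regard the interval as part
of the datum $y$, and write $P_y$ for the law of the solution starting from
$y$. The filtration is denoted by $\mathcal F_t$.

\medskip\noindent
(F1) \emph{Existence.} With $g_N$ in place of $g$ there is a unique global
solution, which is nonnegative and continuous in $\|\cdot\|$ (see
\cite{wal86}, \cite{shi94} and Lemma \ref{max}). It defines $u$ up to the
first time $\sigma_N$ at which $\|u\|_\infty\ge N$, and
$\sigma=\lim\sigma_N$. The strong Markov property holds.

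\medskip\noindent
(F2) \emph{Scaling.} The function $r^\kappa u(r^2t,rx)$ solves (\ref{spde})
on $\I/r$, for another white noise \cite{ms93}.

\medskip\noindent
(F3) \emph{Comparison.} Let $u',u$ be solutions on $\I'\subset\I$ with the
same noise, and let $u'(0)\le u(0)$. Then $u'\le u$ on $[0,\sigma)$, so $u$
blows up no later than $u'$. The same holds with a locally Lipschitz
reaction term vanishing at 0. For $\I'=\I$, see \cite{dp93} and
\cite{shi94}. The general case follows by adding the drift
$-nu\one_{\I\setminus\I'}$ and letting $n\to\infty$; see also Theorem 2.1 of
\cite{jo25}.

\medskip\noindent
(F4) \emph{Positivity.} If $\I=\R$ and $u_0>0$, then the solution with
coefficient $g_N$ is almost surely positive at all $(t,x)$
\cite{mue91s,shi94}.

\medskip\noindent
(F5) \emph{Mueller's theorem.} If $\I$ is bounded, then
$P(\sigma<\infty)>0$ \cite{mue00}. By (F3), this holds for every $\I$.

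\medskip
The proof has two parts. The first is a scale invariant bound: before time
$\sigma$, the set where $u>r^{-\kappa}$ has expected area $O(r^3)$, which is
the area of one parabolic box of size $r$. The reason is that each such box
has a fixed chance of causing blow-up, so there cannot be many of them. The
idea of treating separate peaks as independent trials goes back to
\cite{ms93}, and we combine it with an argument of good-$\lambda$ type
\cite{bg70}.

The second part is a regeneration argument. The bound shows that $u$ is
usually regular when it first reaches a high level. At such a time, with a
small fixed probability, it comes close to a rescaled copy of one reference
function. From then on it can be coupled with the reference solution, so
that the two agree \emph{exactly} near the singularity. We arrange that the
number of levels before the first success is geometric. Then the law of
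$U_r$ is close to a measure which depends neither on $r$ nor on $u_0$.
Girsanov's theorem is used here as in the support theorems of \cite{bms95}
and \cite{ajm21}, and as in the feedback couplings of \cite{hai02} and
\cite{mat02}. The randomization is a form of Nummelin's splitting
\cite{num78}.

\section{Proof of Theorem \ref{t1}}

Let $Z(t,x)$ be the Walsh integral of a predictable $f(s,y)$ against a
deterministic kernel bounded in absolute value by $k(t-s,x-y)$. The
inequalities of Burkholder and Young give, for $p\ge2$,
\begin{equation}
\label{young}
E\iint|Z|^p\le C_p\|k\|_2^p\,E\iint|f|^p.
\end{equation}
Write $[f]_\alpha$ for the H\"older seminorm on $\R$. Our first lemma is a
variant of Theorem 1.2 of \cite{sal25}.

\begin{lemma}
\label{max}
Let $p>6$ and $T_0<\infty$. There exist $\alpha=\alpha(p)\in(0,1)$ and
$C,\theta>0$, independent of $\I$, such that for $T\le T_0$ each of the
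fields $Z=G\diamond f$, $G*f$, $G*\partial_xf$ satisfies
\[
E\sup_{t\le T}\left(\|Z(t)\|_p+\|Z(t)\|_\infty+[Z(t)]_\alpha\right)^p
\le CT^\theta E\int_0^T\!\!\int|f|^p.
\]
If the right side is finite, then $Z$ is continuous in $t$ with values in
$L^p\cap C_0(\R)$.
\end{lemma}

\pf{max}
Choose $\alpha$ and $\mu$ with $3/(2p)+\alpha/2<\mu<1/4$. By (\ref{kernel}),
$G_t$ maps $L^p$ into the norm on the left, with operator norm at most
$Ct^{-1/(2p)-\alpha/2}$. For $G_t\partial_x$ there is an extra factor
$t^{-1/2}$. H\"older's inequality in time now handles $G*f$ and
$G*\partial_xf$.

For $G\diamond f$, the factorization formula \cite{dz14} gives
$Z(t)=c\int_0^t(t-s)^{\mu-1}G_{t-s}Y(s)ds$, where $Y$ is the integral of $f$
against $(t-s)^{-\mu}G(t-s,x,y)W(dyds)$. By (\ref{young}),
\[
E\int_0^T\!\!\int|Y|^p\le CT^{p(1/4-\mu)}E\int_0^T\!\!\int|f|^p.
\]
Since $\mu-1/(2p)-\alpha/2>1/p$, H\"older's inequality in time applies
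again. Continuity follows by approximating $f$ or $Y$ in $L^p$ by smooth
functions. \qed

\medskip
From now on $\alpha=\alpha(q)$ and $\|f\|_*=\|f\|+[f]_\alpha$. Suppose that
$\Phi(t,x,z)$ is predictable, vanishes at $z=0$, and is Lipschitz in $z$
with a deterministic constant. By Lemma \ref{max}, Picard iteration and
Gronwall's lemma, the solution of $Z=Z_0+G\diamond\Phi(Z)$ satisfies
\begin{equation}
\label{gron}
E\sup_{t\le1}\|Z(t)\|^q\le C\,E\sup_{t\le1}\|Z_0(t)\|^q.
\end{equation}

\begin{lemma}
\label{gir}
Let $h$ be predictable with $\iint h^2\le K$, and let $u^h$ be the solution
with $\dot W+h$ in place of $\dot W$. For every measurable set $A$ of paths,
\[
P(u\in A)\ge e^{-K}P(u^h\in A)^2,\qquad
|P(u\in A)-P(u^h\in A)|\le\sqrt{e^K-1}.
\]
\end{lemma}

\pf{gir}
By Girsanov's theorem there is a measure $\tilde P$, equivalent to $P$,
under which $\dot W+h$ is white noise, and
$\tilde E(dP/d\tilde P)^2\le e^K$. Under $\tilde P$, $u^h$ has the law of
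$u$. Both claims follow from the Cauchy--Schwarz inequality. \qed

\medskip
For $R\ge2$, let $\mathcal Y_R$ be the set of $y\in\mathcal D(\I)$, with
$\I$ arbitrary, such that $\|y\|_*\le R$ and $y(0)\ge1/R$. Choose
$w=w(R)\le1/2$ so that all such $y$ are at least $1/(2R)$ on $[-w,w]$. The
next lemma says that the noise can build a given bump on top of $y$, and
then remove it.

\begin{lemma}
\label{steer}
Let $R\ge2$, $\delta>0$ and $0\le\psi\in C_c^\infty(-w,w)$. There exist
$s\in(0,\delta]$ and $p>0$ such that for every $y\in\mathcal Y_R$ the
following event has $P_y$-probability at least $p$: $\sigma>s$, and for all
$t\le s$,
\[
u(t)=\sin(\pi t/s)\psi+e(t),\qquad e(t)\ge0,\qquad\|e(t)\|\le R+1.
\]
\end{lemma}

\pf{steer}
Put $\Psi=\sin(\pi t/s)\psi$, $F=\Psi_t-\Psi_{xx}$ and
$N=\|\psi\|_\infty+R+2$. Solve
\[
\tilde u=G_ty+\Psi+Z,\qquad Z=G\diamond g_N(\tilde u),
\]
and let $\Theta$ be the first time that $\|Z\|\ge1/(8R)$. Up to $\Theta$ we
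have $\tilde u<N$ and $\|g_N(\tilde u)\|_q\le C(R,\psi)$. By Lemma
\ref{max}, $P(\Theta\le s)\le1/2$ if $s$ is small, uniformly in $y$.

Representing $G_ty$ by stopped Brownian motion gives
$\|G_ty-y\|_\infty\le CRt^{\alpha/2}$. So for small $s$, we have
$G_ty+Z\ge1/(4R)$ on $[-w,w]$ up to time $\Theta\wedge s$. Hence
$h=\one_{\{t\le\Theta\wedge s\}}F/g(\tilde u)$ satisfies
$\iint h^2\le(4R)^{2\gamma}\int_0^s\!\int F^2$, and $\tilde u=u^h$ up to
$\Theta\wedge s$. On $\{\Theta>s\}$ the path $u^h$ lies in the required
event. Now apply Lemma \ref{gir}. \qed

\begin{lemma}
\label{lump}
For each $a\in(0,1)$ there exists $p_a>0$ with the following property. If
$\I$ contains $n$ disjoint intervals of length at most 1, on each of which
$\int(y\wedge1)dx>a$, then $P_y(\sigma>a)\le(1-p_a)^n$.
\end{lemma}

\pf{lump}
Solutions with Dirichlet conditions on disjoint intervals are independent.
By (F3), it is enough to prove that $P_y(\sigma\le a)\ge p_a$ when
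$|\I|\le1$, $y\le1$ and $\int y\ge a$.

We have $\int G_ty\ge a-C\sqrt t$. Using this and Lemma \ref{max}, choose
$t_1\le a/3$, depending only on $a$, such that $\max G_{t_1}y\ge a/2$, and
such that the stochastic term of the equation with coefficient $g_2$ has
norm $\|\cdot\|_*$ at most $a/4$ throughout $[0,t_1]$ with probability at
least $1/2$. On that event $u<2$ up to time $t_1$, and a translate of
$u(t_1)$ belongs to $\mathcal Y_R$ for some $R=R(a)$.

By (F5) and (F2), we can find $\rho\le w(R)$ and
$0\le\psi\in C_c^\infty(0,\rho)$ such that the solution on $(0,\rho)$
starting from $\psi$ blows up by time $a/3$ with positive probability. By
Lemma \ref{steer}, with a probability depending only on $a$, $u$ lies above
a translate of $\psi$ after a further time at most $a/3$. The Markov
property and (F3) finish the proof. \qed

\medskip
We come to the basic estimate. Here $|\cdot|$ denotes Lebesgue measure, and
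\[
m_0=1+\int u_0^{1/\kappa}dx.
\]
This quantity is finite and invariant under the scaling (F2).

\begin{lemma}
\label{weak}
There exists $C=C(\gamma)$ such that for all $\lambda>0$,
\[
E\left|\{(t,x):0<t<\sigma,\ u(t,x)>\lambda\}\right|\le Cm_0\lambda^{-\nu}.
\]
\end{lemma}

\pf{weak}
Fix $N$, and let
\[
\bar u=u\one_{\{0<t<\sigma_N\wedge N\}},\qquad
m=\sup_{\lambda>0}\lambda^\nu E|\{\bar u>\lambda\}|.
\]
Since $\bar u\le N$ and $E\iint\bar u\le N\|u_0\|_1$, we have $m<\infty$.
Integrating over levels, we get for $0<p<\nu<p'$ and $K>0$
\begin{equation}
\label{layer}
E\iint\bar u^p\one_{\{\bar u>K\}}\le CmK^{p-\nu},\qquad
E\iint\bar u^{p'}\one_{\{\bar u\le K\}}\le CmK^{p'-\nu}.
\end{equation}
The number $m$ is also invariant under (F2). Rescaling, we may therefore
assume that the level to be estimated is $\lambda=5$.

Fix $\delta\in(0,1)$ and $K>1$, and put $t'=(t-\delta)^+$. Where
$\bar u>0$, we have
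\[
u(t)=G_{t-t'}u(t')+Z_1(t)+Z_2(t).
\]
Here $Z_1$ and $Z_2$ are the stochastic convolutions over $[t',t]$ of
$\bar u^\gamma\one_{\{\bar u\le1\}}$ and
$\bar u^\gamma\one_{\{\bar u>1\}}$. Since $2\gamma<\nu<6\gamma$,
(\ref{young}) and (\ref{layer}) give
\[
E\iint|Z_1|^6\le C\delta^{3/2}m,\qquad E\iint|Z_2|^2\le C\delta^{1/2}m.
\]
For $t\le\delta$, the set where $G_tu_0>1$ has area at most $\delta m_0$.
For $t>\delta$,
\[
G_\delta u(t')\le1+G_\delta\left(\bar u\one_{\{\bar u>K\}}\right)(t')
+KG_\delta\one_{\{u(t')>1\}}.
\]
By (\ref{layer}), the middle term has expected integral at most
$CmK^{1-\nu}$. So it remains to estimate the set where $\delta<t<\sigma$ and
the last term exceeds 1.

For $a\in(0,\delta]$ and $s<\sigma$, call an interval $\I\cap(j,j+1)$, with
$j$ an integer, \emph{loaded} at time $s$ if the integral of $u(s)\wedge1$
over it exceeds $a$. Let $n(s)$ be the number of loaded intervals. The
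intervals which are not loaded at time $t'$ contribute at most
$CKa\delta^{-1/2}$ to the last term. Choose $a=a(\delta,K)$ so that this is
at most $1/2$. By Markov's inequality, the last term then exceeds 1 on a set
of $x$ of length at most $2Kn(t')$.

By Lemma \ref{lump}, $P(\sigma>s+\delta\,|\,\mathcal F_s)\le(1-p_a)^{n(s)}$
on $\{\sigma>s\}$. Since $n(1-p)^n\le p^{-1}(1-(1-p)^n)$, it follows that
\[
E[n(s);\sigma>s+\delta]\le p_a^{-1}P(s<\sigma\le s+\delta).
\]
The integral of the right side over $s>0$ is at most $\delta/p_a$.

Collecting these bounds and taking the supremum over the original level, we
find that
\[
5^{-\nu}m\le C\left(\delta^{1/2}+K^{1-\nu}\right)m+\delta m_0+2K\delta/p_a.
\]
Choose $\delta$ small and $K$ large, absorb the first term on the right, and
let $N\to\infty$. \qed

\medskip
Consequently, (\ref{layer}) holds for $u\one_{\{0<t<\sigma\}}$, with $m_0$
in place of $m$. We draw two conclusions from this.

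For small $r>0$, let $T(r)$ be the first time that
$\|u\|_\infty=r^{-\kappa}$. If $T(r)<\infty$, let $X(r)$ be the leftmost
maximum point of $u(T(r))$, and put
\[
Y_r(x)=r^\kappa u(T(r),X(r)+rx).
\]

\begin{lemma}
\label{reg}
For $R\ge2$,
\[
\limsup_{r\to0}P\left(T(r)<\infty,\ Y_r\notin\mathcal Y_R\right)
\le Cm_0R^{-q}.
\]
\end{lemma}

\pf{reg}
Clearly $P(T(r)<r^2)\to0$. Rescale so that $r=1$, and write $T=T(1)$. For an
integer $n\ge1$, let $\zeta(t)=t-n+1$. For $n-1\le t\le T$, we have
$\zeta u=G*u+G\diamond(\zeta u^\gamma)$, with the integrals starting at time
$n-1$. Since $u\le1$ before $T$, Lemma \ref{max} gives
\[
E\left[\|u(T)\|_*^q;\ n\le T<n+1\right]
\le CE\int_{n-1}^{n+1}\!\!\int u^q\one_{\{t<T\}}.
\]
By (\ref{layer}), the sum over $n$ is at most $Cm_0$. Since $Y_r(0)=1$,
Markov's inequality completes the proof. \qed

\medskip
For $\chi\in C_c^2(\R)$, the weak form of (\ref{spde}) shows that for
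$t<\sigma$,
\begin{equation}
\label{loc}
\chi u=G_t(\chi u_0)+G*(\chi''u)-2G*\partial_x(\chi'u)
+G\diamond(\chi u^\gamma).
\end{equation}

\begin{lemma}
\label{far}
Let $\I=\R$ and $u_0>0$. Almost surely,
$\sup_{t<\sigma\wedge1}u(t,x)\to0$ as $|x|\to\infty$, and $u$ is bounded
away from 0 on $[0,\sigma\wedge1)\times[-L,L]$ for every $L$.
\end{lemma}

\pf{far}
Choose an integer $k\ge3$ with $2q/k<\nu$, and then $p>6$ with
$(\gamma-1)p-1/k<\nu$. For $z\in\R$, let $\eta_z(x)=(1-(x-z)^2)^+$ and
$\chi_z=\eta_z^k$. Fix $\eps\in(0,1)$. Let $\Theta_z$ be the first time
$t<\sigma\wedge1$ at which $\|\chi_zu(t)\|_\infty\ge\eps$, with
$\Theta_z=\infty$ if there is none.

For $|z|$ larger than some $z_0$, we have $\|\chi_zu_0\|_\infty\le\eps/2$.
Stop the integrands in (\ref{loc}) at $\Theta_z\wedge\sigma$. Apply Lemma
\ref{max} with exponent $p$ to the stochastic term, and with exponent $q$ to
the other two convolutions. For $|z|>z_0$ this gives
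\[
P(\Theta_z<\infty)\le C_\eps E\int_0^\sigma\!\!\int
\left[(\eta_z^{k-2}u)^q+(\eta_z^ku^\gamma)^p\right]
\one_{\{\eta_z^ku\le1\}}\,dxdt.
\]
Now integrate the integrand over $z$. Where $u\le1$, the result is at most
$C(u^q+u^{\gamma p})$, and both exponents exceed $\nu$. Where $u>1$, only
those $z$ with $0<\eta_z(x)\le u^{-1/k}$ contribute, and they form a set of
length at most $2u^{-1/k}$. The result is then at most
$C(u^{2q/k}+u^{(\gamma-1)p-1/k})$, and both exponents are less than $\nu$.

By (\ref{layer}), the set $\{z:\Theta_z<\infty\}$ has finite length almost
surely. This set contains $[x-1/2,x+1/2]$ whenever $u(t,x)\ge(4/3)^k\eps$
for some $t<\sigma\wedge1$. Hence such $x$ form a bounded set, and the first
claim follows.

For the second claim, let $u_n$ solve the equation with coefficient $g_1$
and initial function $u_0/n$. By (\ref{gron}), almost surely there is an $n$
such that $u_n<1$ on $[0,1]\times\R$. This $u_n$ solves (\ref{spde}) up to
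time 1. It is continuous and positive by (F4), and it lies below $u$ by
(F3). \qed

\medskip
Fix $\eps\in(0,1/10)$. By Lemma \ref{lump}, there is an integrable, strictly
positive $\phi\in\mathcal D(\R)$ such that the solution $v$ on $\R$ starting
from $\phi$ satisfies $P(\sigma_v<1)>1-\eps$. Indeed, it is enough to take
$\phi\ge1$ on a long interval. This $v$ is our reference solution.

\begin{lemma}
\label{couple}
There exist $t_0\in(0,1/2)$, $L\ge1$, $M\ge2$ and $\delta>0$ with the
following property. Put
\[
Q=[2t_0,1]\times[-L,L],\qquad Q'=[t_0,1]\times[-L-1,L+1].
\]
If $y\in\mathcal D(\I)$ and $\|y-\phi\|\le\delta$, then
$[-L-2,L+2]\subset\I$. Moreover, the solution $u$ starting from $y$ can be
coupled with $v$ so that, with probability at least $1-5\eps$, we have
$\sigma_u=\sigma_v\in(2t_0,1)$ and, at all times before $\sigma_v$,
\[
u=v\ \mbox{ on }Q',\qquad\max(u,v)\le M\ \mbox{ off }Q.
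\]
\end{lemma}

\pf{couple}
By Lemma \ref{far}, we can choose $t_0$, $L$ and $M$ so that, with
probability at least $1-2\eps$, we have $2t_0<\sigma_v<1$ and, before
$\sigma_v$,
\begin{equation}
\label{frame}
v<M-1\ \mbox{ off }Q,\qquad v>2/M\ \mbox{ for }|x|\le L+2.
\end{equation}
Let $\delta_1\in(0,1)$ be a small number to be chosen later. Since $\phi>0$,
taking $\delta<\delta_1$ small forces $\I$ to contain any prescribed compact
set. By Lemma \ref{far}, we may thus assume that $[-L-2,L+2]\subset\I$ and
that, with probability at least $1-\eps$,
\begin{equation}
\label{ends}
v<\delta_1\ \mbox{ on }\partial\I
\end{equation}
before $\sigma_v\wedge1$. Let $\Theta$ be the minimum of $\sigma_v\wedge1$
and the first time that (\ref{frame}) or (\ref{ends}) fails. The constants
$C$ below do not depend on $\delta_1$, $n$, $y$ or $\I$.

We construct the difference $D$ of the two solutions by means of a damping
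term which becomes infinite on $Q'$. Take a smooth
$\eta:[0,1]\times\R\to[0,1]$ which vanishes on $Q'$, and equals 1 when $t=0$
or $|x|\ge L+2$. Put
\[
\eta_n=\eta+1/n,\qquad k_n=K\eta_n^{-2}\one_{\{|x|\le L+2\}}.
\]
For a large $K$ independent of $n$, we have
$(\partial_t-\partial_x^2+k_n)\eta_n^6\ge0$. Let $\Gamma_n$ be the Dirichlet
fundamental solution of $\partial_t-\partial_x^2+k_n$ on $\I$. By the
Feynman--Kac formula,
\begin{equation}
\label{fk}
0\le\Gamma_n(t,x;s,z)\le G(t-s,x,z),\qquad
\int\Gamma_n(t,x;s,z)\eta_n^6(s,z)dz\le\eta_n^6(t,x).
\end{equation}
Let $H_n$ solve $(\partial_t-\partial_x^2+k_n)H_n=0$ on $\I$, with initial
value $y-\phi$ and boundary value $-v\one_{\{t<\Theta\}}$. It is adapted.
Since $\eta_n\ge1$ on the parabolic boundary, $|H_n|\le\delta_1\eta_n^6$.

Define
\[
\Phi(t,x,d)=\one_{\{t<\Theta\}}\left[g_M(v(t,x)+d)-g_M(v(t,x))\right],
\]
which is uniformly Lipschitz in $d$ and vanishes at $d=0$. Let $D_n$ solve
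$D_n=H_n+\Gamma_n\diamond\Phi(D_n)$, and write $|||\cdot|||$ for the norm of
$L^q(P)$. The inequalities of Burkholder and Minkowski give
\[
|||D_n(t,x)|||^2\le C\delta_1^2\eta_n^6(t,x)
+C\int_0^t(t-s)^{-1/2}\!\int\Gamma_n(t,x;s,z)\,|||D_n(s,z)|||^2\,dzds.
\]
Apply (\ref{fk}) and Gronwall's lemma to the bounded function
$\sup_x|||D_n|||^2/\eta_n^6$. We get
\begin{equation}
\label{core}
|||D_n|||\le C\delta_1\eta_n^3,\qquad|||k_nD_n|||\le C\delta_1\eta_n.
\end{equation}
For $j>n$,
\[
D_n-D_j=\Gamma_n*\left((k_j-k_n)D_j\right)
+\Gamma_n\diamond\left(\Phi(D_n)-\Phi(D_j)\right).
\]
Since $0\le k_j-k_n\le2Kn^{-1}\eta_j^{-3}$, (\ref{core}) shows that
$|||(k_j-k_n)D_j|||\le C/n$. By Gronwall's lemma, $|||D_n-D_j|||\le C/n$
uniformly in $(t,x)$. So $D_n$ has a limit $D$, and $D=0$ on $Q'$ by
(\ref{core}).

Also by (\ref{core}), $-k_nD_n$ converges in $L^q(P)$, pointwise and
boundedly, to a field $F$ with $|||F|||\le C\delta_1$. This field equals
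$-K\eta^{-2}D$ where $\eta>0$ and $|x|\le L+2$, and it is 0 elsewhere. Let
$H$ solve the heat equation with the same data as $H_n$. Passing to the
limit in $D_n=H-G*(k_nD_n)+G\diamond\Phi(D_n)$, we obtain
\[
D=H+G*F+G\diamond\Phi(D).
\]
The boundary contribution to $H$ is at most $\delta_1$ times the probability
that Brownian motion leaves $\I$ by time 1. Hence $\|H(t)\|\le C\delta_1$.
By Lemma \ref{max} and (\ref{gron}),
\[
E\sup_{t\le1}\|D(t)\|^q\le C\delta_1^q.
\]

Let $\Theta'$ be the minimum of $\Theta$ and the first time that
$\|D(t)\|_\infty\ge1/M$ or $\int_0^t\!\int F^2\ge\delta_1$. Then
$P(\Theta'<\Theta)\le C\delta_1$. Before $\Theta'$, the function
$\tilde u=v+D$ on $\I$ has initial value $y$ and boundary value 0. It
satisfies $g(\tilde u)=g(v)+\Phi(D)$, because $D=0$ on $Q'$, while $v$ and
$\tilde u$ are less than $M$ off $Q$. Also, $\tilde u\ge1/M$ where $F\ne0$.
By uniqueness, $\tilde u=u^h$ before $\Theta'$, where
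\[
h=\one_{\{t<\Theta'\}}F/g(\tilde u),\qquad\iint h^2\le M^{2\gamma}\delta_1.
\]
Choose $\delta_1$ so that $C\delta_1\le\eps$ and so that, by Lemma
\ref{gir}, the laws of $u^h$ and $u$ differ by at most $\eps$ in total
variation. With probability at least $1-4\eps$, we have
$\Theta'=\sigma_v\in(2t_0,1)$. On this event $u^h$ blows up exactly at
$\sigma_v$, and has all the stated properties. A maximal coupling of $u^h$
with $u$ completes the proof. \qed

\medskip
We now set up the regeneration. Keep $\eps,\phi,t_0,L,M,\delta$ as above. By
Lemma \ref{reg}, we may choose $R$ such that
\begin{equation}
\label{good}
\limsup_{r\to0}P\left(T(r)<\infty,\ Y_r\notin\mathcal Y_R\right)\le\eps^2.
\end{equation}
\emph{This is the only choice which depends on $\I$ and $u_0$, and any
larger $R$ will do.}

Take $0\le\psi_0\in C_c^\infty(\R)$ with $\|\psi_0-\phi\|\le\delta/2$. Since
$\kappa q>1$, we can choose $\rho\in(0,1)$ such that
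$\rho^{\kappa-1/q}(R+1)\le\delta/2$, and such that
$\psi=\rho^{-\kappa}\psi_0(\cdot/\rho)$ is supported in $(-w,w)$. Let $s$
and $p<1$ be given by Lemma \ref{steer} for this $\psi$. Choose
$\vartheta\in(0,1)$ with $\vartheta^{-\kappa}>\|\psi\|_\infty+R+1$, and let
$n=\lceil p^{-1}\log(1/\eps)\rceil$. None of these constants depends on $r$.
For small $r>0$ and $0\le i\le n$, define
\[
a_i=\sqrt{t_0}\,\vartheta^{n-1-i},\qquad\ell_i=r/a_i,\qquad
r_i=\ell_i/\rho.
\]
Note that $r_{i+1}=\vartheta r_i$. Write
\[
T_i=T(r_i),\qquad S_i=T_i+r_i^2s/2,\qquad
\mathcal G_i=\{T_i<\infty,\ Y_{r_i}\in\mathcal Y_R\}.
\]

For $i<n$, let $\mathcal E_i$ be the event that $\mathcal G_i$ occurs and
that $r_i^\kappa u(T_i+r_i^2t,X(r_i)+r_ix)$ behaves as in Lemma \ref{steer}
for $0\le t\le s/2$. Then
$\pi_i=P(\mathcal E_i\,|\,\mathcal F_{T_i})\ge p$ on $\mathcal G_i$. By the
choice of $\vartheta$, we have $S_i<T_{i+1}$ on $\mathcal E_i$, and
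$\mathcal E_i$ belongs to both $\mathcal F_{S_i}$ and
$\mathcal F_{T_{i+1}}$. Put
\[
\hat u_i(t,x)=\ell_i^\kappa u(S_i+\ell_i^2t,X(r_i)+\ell_ix).
\]
On $\mathcal E_i$ we have $\hat u_i(0)=\psi_0+\rho^\kappa e(s/2,\rho\,\cdot)$,
and therefore
\begin{equation}
\label{near}
\|\hat u_i(0)-\phi\|\le\delta.
\end{equation}

Let $\omega_0,\dots,\omega_{n-1}$ be independent uniform variables on
$[0,1]$, independent of the noise. Declare trial $i$ a success on the event
\[
\left(\mathcal E_i\cap\{\omega_i\le p/\pi_i\}\right)\cup
\left(\mathcal G_i^c\cap\{\omega_i\le p\}\right).
\]
Given $\mathcal F_{T_i}$ and $\omega_0,\dots,\omega_{i-1}$, this event has
probability exactly $p$. It is determined by $\mathcal F_{T_{i+1}}$ and
$\omega_i$. So if $J$ is the index of the first success, then
$P(J=i\,|\,\mathcal F_{T_0})=p(1-p)^i$ for $i<n$.

Let $\Omega_\infty$ be the event that $T(r)<\infty$ for all $r$. It contains
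$\{\sigma<\infty\}$. Let $A\subset\Omega_\infty$ be determined by $u$. Since
$T(r)\uparrow\sigma$, there are events $A_r\in\mathcal F_{T_0}$, contained
in $\{T_0<\infty\}$, with $P(A_r\triangle A)\to0$ as $r\to0$. Put
\[
A_r^i=A_r\cap\{J=i\}\cap\mathcal G_i\subset\mathcal E_i.
\]
We have $P(\{T_0<\infty\}\setminus\Omega_\infty)\to0$. So by (\ref{good}),
\[
P\left(A_r\cap\{J=i\}\cap\mathcal G_i^c\right)
\le p\,P\left(\{T_0<\infty\}\cap\mathcal G_i^c\right)\le p\eps^2+o(1).
\]
Since $np\eps^2\le\eps$ and $(1-p)^n\le\eps$, we conclude that as $r\to0$,
\begin{eqnarray}
\label{geo}
\sum_{i<n}\left|P(A_r^i)-P(A)p(1-p)^i\right|&\le&\eps+o(1),\\
\label{cover}
P\Big(A\,\triangle\bigcup_{i<n}A_r^i\Big)&\le&2\eps+o(1).
\end{eqnarray}
The events $A_r^i$ are disjoint, and $A_r^i$ is determined by
$\mathcal F_{S_i}$ and the $\omega_j$. By the strong Markov property, (F2)
and (\ref{near}), Lemma \ref{couple} applies to the conditional law of
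$\hat u_i$ on $A_r^i$.

\medskip
To prove (i), take $A=\Omega_\infty$. For $i<n$ we have
$r\le\ell_i\le r_i\le Cr$, and on $A_r^i$ we have
$u\le(\vartheta r_i)^{-\kappa}$ up to time $S_i$. By (\ref{cover}) and Lemma
\ref{couple}, there is a constant $K$, independent of $r$, such that the
following holds on $\Omega_\infty$, apart from an event of probability at
most $7\eps+o(1)$. The time $\sigma$ is finite, and there is a compact
interval $\I_r\subset\I$ of length at most $Kr$ such that
\begin{equation}
\label{box}
u\le Kr^{-\kappa}\quad\mbox{for $t<\sigma$, outside }
[\sigma-K^2r^2,\sigma)\times\I_r.
\end{equation}
With probability at least $P(\Omega_\infty)-7\eps$, this occurs along a
sequence of $r$ tending to 0. Since $\eps$ is arbitrary,
$\Omega_\infty=\{\sigma<\infty\}$ almost surely. Moreover, on this event
there is exactly one point $\xi$ near which $u$ is unbounded, $\xi$ lies in
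$\I$, and $u$ is bounded outside each neighborhood of $(\sigma,\xi)$.

Now use (\ref{loc}), with the integrands stopped at $\sigma$ or when $u$
first exceeds $N$ on the support of $\chi$. By Lemma \ref{max}, the right
side is continuous for all $t\ge0$. Letting $\chi$ and $N$ range over a
countable family gives the continuous extension, and proves (i).

Since $\xi\in\I_r$, (\ref{box}) also gives $U_r(z)\le K$ for $|z|\ge2K$. As
$U_{2Kr}=\mathcal S_{2K}U_r$, we have shown that
\begin{equation}
\label{tight}
\lim_{N\to\infty}\limsup_{r\to0}
P\Big(\sigma<\infty,\ \sup_{|z|\ge1}U_r(z)>N\Big)=0.
\end{equation}

To prove (ii), let $V_a$ be the field $U_a$ formed from the reference
solution $v$, to which (i) also applies. Define a measure on $C(B_1)$ by
\[
\Lambda=\sum_{i<n}p(1-p)^i\,
P\left(\sigma_v<\infty,\ V_{a_i}|_{B_1}\in\cdot\,\right).
\]
Suppose that $A_r^i$ occurs and that the coupling of $\hat u_i$ with $v$
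succeeds. Then $\hat u_i$ and $v$ blow up at the same point of $Q$. Since
$a_i\le\sqrt{t_0}$, the backward box of size $a_i$ at that point lies in
$Q'$. Since $r=a_i\ell_i$, it follows that $U_r=V_{a_i}$ on $B_1$. By
(\ref{geo}), (\ref{cover}) and Lemma \ref{couple},
\begin{equation}
\label{main}
\limsup_{r\to0}\,\sup_{\mathcal B}
\left|P\left(A,\ U_r|_{B_1}\in\mathcal B\right)-P(A)\Lambda(\mathcal B)\right|
\le8\eps,
\end{equation}
where $\mathcal B$ ranges over the Borel subsets of $C(B_1)$.

The measure $\Lambda$ depends only on $\gamma$, $\eps$ and $R$. It does not
depend on $r$ or on $A$, and the same $R$ can be used for any two given
solutions. Since $\eps$ is arbitrary, (\ref{main}) shows that the
conditional laws of $U_r|_{B_1}$ given $A$ are Cauchy in total variation,
and that their limit is the same for all $\I$, $u_0$ and $A$.

For any radius $R'$, the restriction $U_r|_{B_{R'}}$ is a fixed function of
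$U_{R'r}|_{B_1}$, so its law converges too. These limits are consistent, and
Kolmogorov's extension theorem gives the measure $\Pi$. This proves (ii).

Invariance of $\Pi$ follows from $\mathcal S_aU_r=U_{ar}$. For mixing, let
$\mathcal B,\mathcal B'\subset C(\mathbf H)$ depend only on the values in
some $B_{R'}$. By (ii), as $r\to0$,
\[
P\left(U_r\in\mathcal B,\ U_{ar}\in\mathcal B'\,|\,\sigma<\infty\right)
\to\Pi(\mathcal B\cap\mathcal S_a^{-1}\mathcal B'),
\]
uniformly in $a\le1$. On the other hand, fix $r$ and let $a\to0$. By (ii)
with $A=\{\sigma<\infty,U_r\in\mathcal B\}$, the left side tends to
$P(U_r\in\mathcal B\,|\,\sigma<\infty)\Pi(\mathcal B')$. Hence
$\Pi(\mathcal B\cap\mathcal S_a^{-1}\mathcal B')\to
\Pi(\mathcal B)\Pi(\mathcal B')$. Such sets generate the Borel
$\sigma$-field, so (iii) holds and the proof of Theorem \ref{t1} is
complete. \qed

\section{Proof of Theorem \ref{t2}}

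Let $U$ have law $\Pi$, and put
\[
M^+(a)=\sup_{|z|\ge a}U(z),\qquad M^-(a)=\inf_{z\in B_a}U(z).
\]
By (\ref{tight}) and Theorem \ref{t1}(ii), $M^+(1)<\infty$ almost surely.
Applying Theorem \ref{t1}(ii) to a reference solution $v$ with
$A=\{\sigma_v<1\}$, and using Lemma \ref{far}, we see that $M^-(1)>0$ almost
surely. By invariance, $M^\pm(a)\in(0,\infty)$ for all $a$.

The following argument is standard for stationary sequences; compare
\cite{tan74}. For either sign, the sequence
$Z_j=\log M^\pm(e^{-j})-\kappa j$ is stationary. Since $M^\pm$ is
nonincreasing, $Z_{j+1}-Z_j\ge-\kappa$. By the ergodic theorem applied to
the increments, $Z_j/j$ converges almost surely, possibly to $+\infty$. By
stationarity, it tends to 0 in probability. So $Z_j/j\to0$ almost surely,
and $M^\pm(a)=a^{-\kappa+o(1)}$ as $a\to0$. Since
$M^-(|z|)\le U(z)\le M^+(|z|)$, we get
\[
U(z)=|z|^{-\kappa+o(1)}\qquad\mbox{as }z\to0.
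\]
This property depends only on the restriction to $B_1$, and whether $U_r$
has it does not depend on $r$. By convergence in total variation, $U_1$ has
it almost surely. This proves (i).

For (ii), note that $r^\kappa\|u(\sigma-r^2)\|_\infty=\sup_xU_r(-1,x)$. The
supremum over $|x|\le N$ converges in law by Theorem \ref{t1}. The supremum
over $|x|\ge N$ is at most $N^{-\kappa}\sup_{|z|\ge1}U_{Nr}(z)$, which by
(\ref{tight}) is small in probability when $N$ is large. The limit lies
between $M^-(1)$ and $M^+(1)$.

For (iii), write $\mathcal R(t)=(\sigma-t)^{\kappa/2}\|u(t)\|_\infty$. Fix
$R$, and let $\mathcal G(r)=\{T(r)<\infty,Y_r\in\mathcal Y_R\}$. We claim
that for each $N$ there exists $c=c(R,N)>0$ such that, on $\mathcal G(r)$,
each of the events
\[
\{\mathcal R(t)\le1/N\mbox{ for some }t\in[T(r),\sigma)\},\qquad
\{\mathcal R(t)\ge N\mbox{ for some }t\in[T(r),\sigma)\}
\]
has conditional probability at least $c$ given $\mathcal F_{T(r)}$.

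For the first event, Lemma \ref{lump} shows that for every small $a$, we
have $\sigma-T(r)\le ar^2$ with conditional probability at least $p_a$. In
that case $\mathcal R(T(r))\le a^{\kappa/2}$.

For the second event, use Lemma \ref{max} to choose $t_1=t_1(R)$ such that
$P_y(\sigma>t_1)\ge1/2$ whenever $\|y\|\le R+1$. Apply Lemma \ref{steer} to
$Y_r$, with $t_1^{\kappa/2}\|\psi\|_\infty\ge N$. With probability at least
$p/2$, the rescaled solution lies above $\psi$ at time $s/2$ and survives
until time $s+t_1$. In that case $\mathcal R(T(r)+r^2s/2)\ge N$. This proves
the claim.

Let $A_j$ be either of the two events, with $r=2^{-j}$. These events
decrease with $j$. By martingale convergence,
$P(A_j\,|\,\mathcal F_{T(2^{-j})})$ tends almost surely to the indicator of
$\bigcap_jA_j$. So $\bigcap_jA_j$ occurs almost surely on the event that
$\mathcal G(2^{-j})$ occurs infinitely often. That event is contained in
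$\Omega_\infty$, and by Lemma \ref{reg} it has probability at least
$P(\sigma<\infty)-Cm_0R^{-q}$. Letting $N\to\infty$ and then $R\to\infty$
gives (iii). \qed

\section{Proof of Theorem \ref{t3}}

Let $P^b$ be the law of the solution with reaction term $b$, and $P^0$ the
law without it. We show that these laws are equivalent on
$\{\sigma<\infty\}$. Put $h_b(u)=b(u)/u^\gamma$, with $h_b(0)=0$, and
\[
\mathcal H(T)=\int_0^{\sigma\wedge T}\!\!\int_\I h_b(u)^2\,dxdt.
\]
We have $h_b(u)^2\le C(1+u^{2(\beta-\gamma)})$, and $2(\beta-\gamma)<\nu$.
So Lemma \ref{weak} gives
\begin{equation}
\label{cost}
E^0\mathcal H(T)\le C(T|\I|+m_0),
\end{equation}
where $C$ depends only on $\gamma$, $\beta$ and $C_b$. We need
$\mathcal H(T)$ to be finite under $P^b$ as well.

First, Lemma \ref{lump} holds under $P^b$, with a constant depending only on
$a$, $\gamma$, $\beta$ and $C_b$. As before, it is enough to treat
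$|\I|\le1$, $y\le1$ and $\int y\ge a$. By (\ref{cost}), there is a $K$ such
that
\[
P^0_y(\sigma\le a,\ \mathcal H(1)<K)\ge p_a/2.
\]
Until $\mathcal H$ reaches $K$, the solution without reaction solves the
equation with reaction, driven by $\dot W-h_b(u)$. Lemma \ref{gir}, whose
proof applies to either equation, gives
$P_y^b(\sigma\le a)\ge e^{-K}p_a^2/4$.

Now repeat the proof of Lemma \ref{weak} under $P^b$, with
$\bar u=u\one_{\{0<t<\sigma_N\wedge T\}}$. The levels $\lambda\le6$
contribute at most $6^\nu T|\I|$ to $m$. A level $\lambda>6$ is moved to 6
by a scaling with $r<1$. This changes the reaction term to
$r^{\kappa+2}b(r^{-\kappa}u)$, which obeys the same bound as $b$, because
$\kappa+2-\kappa\beta=\kappa(4\gamma-3-\beta)>0$.

The decomposition of $u(t)$ has one new term, the convolution of the
reaction over $[t',t]$. Its part coming from $\bar u\le1$ is at most
$2C_b\delta$, which we may take to be at most $1/2$. Since
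$\beta<4\gamma-3<\nu$, (\ref{layer}) shows that its part coming from
$\bar u>1$ has expected $L^1$ norm at most $C\delta m$. So the new term
exceeds 1 on a set of expected area at most $C\delta m$, and this is
absorbed along with the other terms. Hence $m\le C(T|\I|+m_0)$, and
$E^b\mathcal H(T)<\infty$.

Stop the shift $\pm h_b(u)$ when $\mathcal H$ reaches $K$. Lemma \ref{gir}
then shows that $P^b$ and $P^0$ are equivalent on
$\{\sigma<T,\ \mathcal H(T)<K\}$. Letting $K\to\infty$ and $T\to\infty$, we
find that they are equivalent on $\{\sigma<\infty\}$. All the almost sure
statements therefore carry over.

Finally, let $A\subset\{\sigma<\infty\}$ be a set of paths with $P^b(A)>0$.
Then $P^b(\cdot\,|\,A)$ has a density with respect to $P^0$. Approximate
this density in $L^1(P^0)$ by simple functions supported on $A$, and apply
Theorem \ref{t1}(ii) to each of their level sets. This gives convergence to
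$\Pi$ in total variation. The same approximation carries over
(\ref{tight}), and with it Theorem \ref{t2}(ii). \qed

\begin{thebibliography}{Mue91b}

\bibitem[AJM21]{ajm21}
S.~Athreya, M.~Joseph, and C.~Mueller.
\newblock Small ball probabilities and a support theorem for the stochastic
heat equation.
\newblock {\em Ann. Probab.}, 49:2548--2572, 2021.

\bibitem[BG70]{bg70}
D.L. Burkholder and R.F. Gundy.
\newblock Extrapolation and interpolation of quasi-linear operators on
martingales.
\newblock {\em Acta Math.}, 124:249--304, 1970.

\bibitem[BMS95]{bms95}
V.~Bally, A.~Millet, and M.~Sanz-Sol\'e.
\newblock Approximation and support theorem in H\"older norm for parabolic
stochastic partial differential equations.
\newblock {\em Ann. Probab.}, 23:178--222, 1995.

\bibitem[DP93]{dp93}
C.~Donati-Martin and E.~Pardoux.
\newblock White noise driven SPDEs with reflection.
\newblock {\em Probab. Theory Related Fields}, 95:1--24, 1993.

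\bibitem[DZ14]{dz14}
G.~Da~Prato and J.~Zabczyk.
\newblock {\em Stochastic Equations in Infinite Dimensions}.
\newblock Cambridge University Press, second edition, 2014.

\bibitem[FK92]{fk92}
S.~Filippas and R.V. Kohn.
\newblock Refined asymptotics for the blowup of $u_t-\Delta u=u^p$.
\newblock {\em Comm. Pure Appl. Math.}, 45:821--869, 1992.

\bibitem[FM85]{fm85}
A.~Friedman and B.~McLeod.
\newblock Blow-up of positive solutions of semilinear heat equations.
\newblock {\em Indiana Univ. Math. J.}, 34:425--447, 1985.

\bibitem[Fuj66]{fuj66}
H.~Fujita.
\newblock On the blowing up of solutions of the Cauchy problem for
$u_t=\Delta u+u^{1+\alpha}$.
\newblock {\em J. Fac. Sci. Univ. Tokyo Sect. I}, 13:109--124, 1966.

\bibitem[GHL25]{ghl25}
I.~Glogi\'c, M.~Hofmanov\'a, and E.~Luongo.
\newblock Self-similar blowup from arbitrary data for supercritical wave
maps with additive noise.
\newblock arXiv:2510.25326, 2025.

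\bibitem[GK85]{gk85}
Y.~Giga and R.V. Kohn.
\newblock Asymptotically self-similar blow-up of semilinear heat equations.
\newblock {\em Comm. Pure Appl. Math.}, 38:297--319, 1985.

\bibitem[Hai02]{hai02}
M.~Hairer.
\newblock Exponential mixing properties of stochastic PDEs through
asymptotic coupling.
\newblock {\em Probab. Theory Related Fields}, 124:345--380, 2002.

\bibitem[JO25]{jo25}
M.~Joseph and S.~Ovhal.
\newblock Blowup for the multiplicative stochastic heat equation with
superlinear drift.
\newblock arXiv:2511.23403, 2025.

\bibitem[Mat02]{mat02}
J.C. Mattingly.
\newblock Exponential convergence for the stochastically forced
Navier--Stokes equations and other partially dissipative dynamics.
\newblock {\em Comm. Math. Phys.}, 230:421--462, 2002.

\bibitem[MS93]{ms93}
C.~Mueller and R.~Sowers.
\newblock Blow-up for the heat equation with a noise term.
\newblock {\em Probab. Theory Related Fields}, 97:287--320, 1993.

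\bibitem[Mue91a]{mue91l}
C.~Mueller.
\newblock Long time existence for the heat equation with a noise term.
\newblock {\em Probab. Theory Related Fields}, 90:505--518, 1991.

\bibitem[Mue91b]{mue91s}
C.~Mueller.
\newblock On the support of solutions to the heat equation with noise.
\newblock {\em Stochastics Stochastics Rep.}, 37:225--245, 1991.

\bibitem[Mue00]{mue00}
C.~Mueller.
\newblock The critical parameter for the heat equation with a noise term to
blow up in finite time.
\newblock {\em Ann. Probab.}, 28:1735--1746, 2000. arXiv:math/9902126.

\bibitem[Num78]{num78}
E.~Nummelin.
\newblock A splitting technique for Harris recurrent Markov chains.
\newblock {\em Z. Wahrsch. Verw. Gebiete}, 43:309--318, 1978.

\bibitem[Sal25]{sal25}
M.~Salins.
\newblock Solutions to the stochastic heat equation with polynomially
growing multiplicative noise do not explode in the critical regime.
\newblock {\em Ann. Probab.}, 53, 2025. arXiv:2309.04330.

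\bibitem[Shi94]{shi94}
T.~Shiga.
\newblock Two contrasting properties of solutions for one-dimensional
stochastic partial differential equations.
\newblock {\em Canad. J. Math.}, 46:415--437, 1994.

\bibitem[SZ26]{sz26}
M.~Salins and Y.~Zhang.
\newblock Positive probability of explosion for stochastic heat equation
with superlinear accretive reaction term and polynomially growing
multiplicative noise.
\newblock arXiv:2605.11319, 2026.

\bibitem[Tan74]{tan74}
D.~Tanny.
\newblock A zero-one law for stationary sequences.
\newblock {\em Z. Wahrsch. Verw. Gebiete}, 30:139--148, 1974.

\bibitem[Wal86]{wal86}
J.B. Walsh.
\newblock An introduction to stochastic partial differential equations.
\newblock In {\em \'Ecole d'\'Et\'e de Probabilit\'es de Saint-Flour
XIV-1984}, Lecture Notes in Math. 1180. Springer, 1986.

\end{thebibliography}

\end{document}
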